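\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amssymb,geometry,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{intro}{Theorem}
\renewcommand{\theintro}{\Alph{intro}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Co}{\mathbb C}
\newcommand{\Pp}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\Os}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cN}{\mathcal N}
\newcommand{\cQ}{\mathcal Q}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Nef}{Nef}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\SL}{SL}
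\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}

\title{The cone conjecture and the second Chern class}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Morrison's cone conjecture for the nef cone of a Calabi--Yau manifold of any dimension in two cases: when every non-trivial pseudoeffective line bundle is big, and when the Picard number is two. The proofs rest on upper and lower bounds for the second Chern class against a real polarization.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In this paper, a \emph{Calabi--Yau manifold} is a simply connected smooth complex projective variety $X$ of dimension $n\ge3$ with $K_X\sim0$ and $H^0(X,\Omega^p_X)=0$ for $0<p<n$. Let $\Nef^+(X)$ be the convex hull of the rational points of the nef cone. Morrison's cone conjecture \cite{Mor93} asserts that $\Aut(X)$ acts on $\Nef^+(X)$ with a rational polyhedral fundamental domain.

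Its analogues have been proved for surfaces \cite{Tot10}, abelian varieties \cite{PS12} and hyperk\"ahler manifolds (see \cite{AV17}). F.~Xu \cite{Xu26} recently treated rationally connected klt Calabi--Yau pairs, assuming the existence of good minimal models. A proof in dimension three has been proposed by Li (see \cite[Section 6]{Rep26}). In arbitrary dimension, Serebrennikov \cite{Ser26} showed that the ample line bundles of a given volume form finitely many orbits. His theorem turns line bundles of bounded volume into automorphisms. To reach the conjecture, one has to find such line bundles near the irrational boundary points of the nef cone. We do this when the boundary of the pseudoeffective cone has no rational ray.

\begin{intro}[Cone conjecture]\label{A}
Let $X$ be a Calabi--Yau manifold such that
\begin{equation}\label{star}
\text{every non-trivial pseudoeffective line bundle on $X$ is big.}\tag{$\star$}
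\end{equation}
Then $\Nef^+(X)$ is the cone of effective nef classes, and $\Aut(X)$ acts on it with a rational polyhedral fundamental domain. If $\dim X$ is odd, then $\Nef(X)$ is rational polyhedral.
\end{intro}

Condition \eqref{star} excludes fibrations and divisorial contractions. It allows flops, even infinite chains of them, as in the threefold of \cite{Ogu14}. In Picard number two no condition is needed.

\begin{intro}[Picard number two]\label{B}
Morrison's cone conjecture holds for every Calabi--Yau manifold $X$ with $\rho(X)=2$. Either both boundary rays of $\Nef(X)$ are rational, or both are irrational, $\dim X$ is even and $\Aut(X)$ is infinite.
\end{intro}

This case was studied by Oguiso \cite{Ogu14} and Lazi\'c--Peternell \cite{LP13}. They showed that $\Aut(X)$ is finite in odd dimension, and that the conjecture holds when $\Aut(X)$ is infinite. What remained was to exclude an irrational ray when $\Aut(X)$ is finite. The next result goes back, for threefolds with $\rho>13$, to Heath-Brown and Wilson \cite{HW92}.

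\begin{intro}[Rational boundary points]\label{C}
Let $X$ be a Calabi--Yau manifold. Suppose that $\rho(X)\ge5$, or that $\rho(X)\ge2$ and $\dim X$ is odd. Then $X$ carries a non-trivial nef line bundle that is not ample.
\end{intro}

According to the preprint \cite{OAI26}, nef line bundles on $X$ are semiample. Granting this, Theorem~\ref{C} produces a non-trivial contraction of $X$, and Theorem~\ref{B} also holds for the effective nef cone. Our proofs do not use that result.

The main technical tool is the following estimate. For an ample real class $D$ and a real class $x$, put
\[
\delta(D)=\min_E\frac{E\cdot D^{n-1}}{(D^n)^{(n-1)/n}},\qquad
\|x\|_D^2=2\Big(\frac{x\cdot D^{n-1}}{D^n}\Big)^2-\frac{x^2\cdot D^{n-2}}{D^n},
\]
where $E$ runs over the non-trivial pseudoeffective line bundles. By the Hodge index theorem, $\|\cdot\|_D$ is a Euclidean norm.

\begin{intro}[Bounds for the second Chern class]\label{D}
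For $n\ge3$ and $\epsilon>0$ there are positive constants $c(n,\epsilon)$ and $C(n)$ with the following properties. Let $X$ be a Calabi--Yau manifold of dimension $n$, and $D$ an ample real class with $D^n=1$.
\begin{enumerate}
\item If $\delta(D)\ge\epsilon$, then $c_2(X)\cdot D^{n-2}\ge c(n,\epsilon)$.
\item If $\delta(D)\ge C(n)$, then $c_2(X)\cdot D^{n-2}\le C(n)$.
\item If $\delta(D)\ge C(n)$, then $\|L\|_D\ge1/C(n)$ for every non-trivial line bundle $L$.
\end{enumerate}
\end{intro}

Since $c_2(X)\cdot D^{n-2}$ and $D^n$ are polynomials in $D$, the first two statements force a non-zero nef class of volume zero to have numerical dimension $n/2$ under \eqref{star}. They also bound the covolume of a suitable lattice as $D$ approaches this class. The third statement then gives the line bundles to which Serebrennikov's theorem applies.

The proof of (1) and (3) compares multiplicities of divisors on a variety and on a projective bundle over its square. This idea comes from \cite{OAI26} and its companion paper on log abundance, where it is carried out for a line bundle by means of Frobenius. A version with ordinary jets appears in \cite{Sur26}. Here we apply it to the cotangent bundle. The necessary sections come from a theorem of Fang and Ma \cite{FM24}, and the possible obstructions are removed by holonomy. Statement (2) follows from Bogomolov's inequality.

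We do not prove the full conjecture. Manifolds with $\rho\ge3$ that fail \eqref{star} are not covered, and we make no claim about the movable cone.

\section{Preliminaries}

\subsection{Notation and conventions}\label{conv}
Throughout, $X$ is a Calabi--Yau manifold of dimension $n$, and $\Omega=\Omega^1_X$. The group $\Pic(X)$ is a lattice in $N^1(X)=H^{1,1}(X,\R)$. We write $x\le y$ if $y-x$ is pseudoeffective. The bundle $\Pp(V)$ parametrizes rank one quotients of $V$. Its tautological class is $\xi$ and its projection is $\pi$; pullbacks are often omitted.

We use the Khovanskii--Teissier inequalities and Siu's criterion: if $A,B$ are nef and $A^n>nA^{n-1}\cdot B$, then $A-B$ is big. For these results and for multiplier ideals we refer to \cite{Laz04}. The nef cone of $X$ is locally rational polyhedral inside the big cone \cite[Theorem 5.7]{Kaw88}.

A curve class is movable if and only if it is non-negative on effective divisors \cite{BDPP13}. Slope stability with respect to a movable class has the usual properties \cite{GKP16}: Harder--Narasimhan filtrations exist, $\mu_{\max}$ is additive under tensor products, and Bogomolov's inequality holds on surfaces.

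In \S\ref{tensor} and in Sections \ref{pos} and \ref{main}, we fix an ample class $D$ with $1\le D^n\le2$. It is rational unless stated otherwise. We put $\deg x=x\cdot D^{n-1}$, and $\delta$ denotes the least degree of a non-trivial pseudoeffective line bundle. We fix $m_0$ such that $m_0D$ is very ample and $\Omega$ is semistable on a general complete intersection curve of members of $|m_0D|$; this is possible by the Mehta--Ramanathan theorem. The constants implicit in $\lesssim$ depend only on $n$, and on $\epsilon$ when we assume $\delta\ge\epsilon$.

\subsection{Tensor bundles}\label{tensor}
A \emph{tensor bundle} is a bundle associated with $T_X$ by a rational representation of $\SL_n$. The Ricci-flat metrics on $X$ have holonomy $\mathrm{SU}(n)$ \cite{Bea83}. Hence an irreducible representation gives a bundle that is stable for every polarization, the global sections of a tensor bundle are the invariants of the representation (Bochner's principle), and $c_2(X)\cdot D^{n-2}>0$.

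\begin{lemma}\label{sections}
Let $W$ be a tensor bundle and $L$ a line bundle with $H^0(W\otimes L)\ne0$. Then $L$ is pseudoeffective, and
\[
h^0(W\otimes L)\le2\rk W\cdot(\deg L+m_0)^n.
\]
In particular, a non-zero subsheaf of smaller rank in an irreducible tensor bundle has degree at most $-\delta$.
\end{lemma}

\begin{proof}
Torsion-free quotients of $\Omega^{\otimes k}$ have pseudoeffective determinant \cite[Theorem 1.2]{CP19}. This gives the first assertion, and the last one follows from it by stability.

Put $H=m_0D$ and $\ell=L\cdot H^{n-1}/H^n$. Take a general flag $X=X_n\supset\dots\supset X_1$ cut out by members of $|H|$. The bundle $W|_{X_1}$ is semistable of degree zero. We claim that $h^0(X_i,W\otimes L)$ vanishes if $\ell<0$, and is at most $\rk W\cdot H^n(\ell+1)^i$ otherwise. For $i=1$ this is the standard bound on a curve. The general case follows from
$h^0(X_i,W\otimes L)\le\sum_{j\ge0}h^0(X_{i-1},W\otimes L(-jH))$.
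\end{proof}

Let $J$ be the group of $2$-jets of volume-preserving automorphisms of the germ $(\Co^n,0)$. Then $J=\SL_n\ltimes R$, where $R$ is the irreducible $\SL_n$-module of trace-free symmetric bilinear maps $\Co^n\times\Co^n\to\Co^n$. Fix a holomorphic volume form on $X$. The $2$-jets of charts in which it is standard form a principal $J$-bundle. So each rational $J$-module $U$ defines a vector bundle $U_X$.

\begin{lemma}\label{bochner}
We have $H^0(X,U_X)=U^J$. The same holds for $(J\times J)$-modules on $X\times X$.
\end{lemma}

\begin{proof}
The obstruction $a\in H^1(X,R_X)$ to reducing the structure group to $\SL_n$ is non-zero. Indeed, a reduction would give a holomorphic connection on $T_X$, whereas $c_2(X)\ne0$.

We argue by induction on $\dim U$. Put $U_0=U^R\ne0$, and let $s$ be a section of $U_X$. Its image modulo $U_0$ is a $J$-invariant vector, which we lift to an $\SL_n$-invariant vector $u\in U$. The map $\varphi\colon R\to U_0$, $w\mapsto wu-u$, is linear and $\SL_n$-equivariant. The existence of $s$ means that $\varphi(a)=0$. If $\varphi\ne0$, then $\varphi$ is a split injection, which is impossible. Thus $u$ is $J$-invariant, and Bochner's principle applies to the section $s-u$ of $(U_0)_X$. On $X\times X$ we treat one factor at a time.
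\end{proof}

\subsection{Finiteness of orbits}
We use the following results on projective klt varieties with trivial canonical class.
\begin{itemize}
\item Those of fixed dimension that carry an ample Weil divisor of bounded volume form a bounded family \cite[Corollary 1.6]{Bir23}.
\item A bounded family contains only finitely many of them from a given crepant birational class, up to isomorphism \cite[Theorem 5.5]{Ser26}.
\item On each of them, the ample Cartier classes of a given volume form finitely many orbits under automorphisms \cite[Theorem 5.6]{Ser26}.
\end{itemize}

\begin{proposition}\label{compact}
The volumes of big line bundles on $X$ have a positive lower bound. For each $K>0$ there is a compact set $\mathcal K\subset N^1(X)$ with the following property. If $D$ is an ample real class with $D^n=1$, and $B\cdot D^{n-1}\le K$ for some big line bundle $B$, then $D\in\Aut(X)\cdot\mathcal K$.
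\end{proposition}

\begin{proof}
A big line bundle $B$ has an ample model $\varphi_B\colon X\dashrightarrow X_B$ \cite{BCHM10}. It is crepant birational to $X$, and $(\varphi_B)_*B$ is an ample Weil divisor of volume $\vol(B)$. If this volume is bounded, there are finitely many $X_B$ up to isomorphism. Their class groups are finitely generated, so the Cartier index of $(\varphi_B)_*B$ is bounded. Hence there are finitely many pairs $(X_B,(\varphi_B)_*B)$, up to isomorphism and numerical equivalence. This proves the first assertion.

Let $H_B$ be the pullback of $(\varphi_B)_*B$ to a common resolution. Then $H_B\cdot D^{n-1}\le K$, so $H_B^k\cdot D^{n-k}\le K^k$ for all $k$ by the Khovanskii--Teissier inequalities. In particular $\vol(B)\le K^n$. By Siu's criterion, $D\le CH_B$ with $C$ depending only on $X$ and $K$.

By the first paragraph, a birational automorphism $g$ of $X$ takes $H_B$ to one of finitely many fixed classes. As $g$ is an isomorphism in codimension one, $g^*D$ has volume one and is bounded. So it lies in a fixed compact subset of the big cone. By finiteness of models \cite[Corollary 1.1.5]{BCHM10}, this subset meets only finitely many translates of the ample cone. Two birational automorphisms that give the same translate differ by an automorphism.
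\end{proof}

\section{Positivity and multiplicities}\label{pos}

\subsection{From curvature to pseudoeffectivity}
We need two analytic results. First, on a projective manifold of dimension $N$ with $h^{2,0}=0$, every class in the interior of the movable cone of curves contains a smooth closed strictly positive $(N-1,N-1)$-form \cite{Tom10,FX14}.

The second is the numerical criterion of Fang and Ma \cite{FM24}, in the case where the given form has components of bidegrees $(n-1,n-1)$ and $(n,n)$ only. Let $\gamma$ be a smooth closed strictly positive $(n-1,n-1)$-form on $X$. Suppose that $n\gamma\cdot D<D^n$, and that $\gamma\cdot E<D^{n-1}\cdot E$ for every prime divisor $E$. Then, for a volume form $dV$ of mass $D^n-n\gamma\cdot D$, there is a K\"ahler form $\omega\in D$ such that
\begin{equation}\label{FM}
\omega^n=n\,\gamma\wedge\omega+dV.
\end{equation}
The duality argument below is in the spirit of \cite{Pop16}.

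\begin{proposition}\label{psef}
Here $D$ may be real.
\begin{enumerate}
\item For $x\in N^1(X)$ there is a class $G\ge0$ with $x+G\ge0$ and $\deg G\lesssim\|x\|_D$.
\item There is a class $G\ge0$ on $X$ with $\xi+G\ge0$ on $\Pp(\Omega)$ and $\deg G\lesssim(c_2(X)\cdot D^{n-2})^{1/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $(Y,\zeta,\kappa)$ be $(X,x,\|x\|_D)$ or $(\Pp(\Omega),\xi,(c_2(X)\cdot D^{n-2})^{1/2})$. For \emph{every} K\"ahler form $\omega\in D$, the class $\zeta$ contains a smooth form bounded below by $-\pi^*(u\omega)$, where $u\ge0$ is a continuous function on $X$ with
\[
\int_Xu\,\omega^n\le C_1\kappa,\qquad C_1=C_1(n).
\]
In the first case take the harmonic representative of $x$. Its $L^2$-norm is $\lesssim\kappa$ by the Hodge--Riemann relations. In the second case take the form induced by a Hermitian--Einstein metric on $\Omega$ with respect to $\omega$ \cite{UY86}. The curvature of this metric has $L^2$-norm $\lesssim\kappa$ by the Chern--Weil formula.

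Suppose that $\zeta+G$ is not pseudoeffective for any $G$ in the compact convex set $\{G\ge0:\deg G\le2C_1\kappa\}$. By separation, there is a smooth closed strictly positive form $\Theta$ of bidimension $(1,1)$ on $Y$ with $\Theta\cdot(\zeta+G)<0$ for all these $G$. Put $\gamma=\pi_*\Theta$. Scale $\Theta$ so that the maximum of $\gamma\cdot G/\deg G$ over the non-zero classes $G\ge0$ is $1/2n$. Then \eqref{FM} has a solution $\omega$, and
\[
\Theta\cdot\zeta\ge-\int_Xu\,\gamma\wedge\omega\ge-\frac1n\int_Xu\,\omega^n\ge-\frac{C_1\kappa}n.
\]
Some $G$ in our set has $\gamma\cdot G=C_1\kappa/n$. This is a contradiction.
\end{proof}

\subsection{Generic generation}

\begin{definition}\label{width}
A $\Q$-divisor $G$ on $X$ \emph{dominates} a vector bundle $V$ if $V^{\otimes k}(kG)$ and $(V^\vee)^{\otimes k}(kG)$ are generically generated by global sections for some $k>0$ with $kG$ integral. The \emph{width} $w(V)$ is the infimum of the degrees of such $G$.
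\end{definition}

Taking determinants, we see that a multiple of $G$ is effective and that $|\mu(V)|\le\deg G$. Domination turns tensors into divisors. Let $M$ be a line bundle on a smooth variety that maps onto $X$, and let $s$ be a non-zero section of $V^{\otimes a}\otimes M$. Pair $s^{\otimes k}$ with a general section of $(V^\vee)^{\otimes ak}(akG)$. We get an effective $\Q$-divisor in the class $M+aG$ whose multiplicity at each point is at least the order of $s$. We call this operation \emph{contraction}.

\begin{lemma}\label{generation}
There is $C_2=C_2(n)$ with the following property. Let $G$ be a $\Q$-divisor such that $\xi+G$ is big on $\Pp(\Omega)$ and $C_2\deg G<\delta$. Then, for every rational $\eta>0$, the bundle $\Omega^{\otimes k}(k(n+1)G+k\eta D)$ is generically generated for sufficiently divisible $k$. In particular, $w(\Omega)\le n^2\deg G$.
\end{lemma}

\begin{proof}
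We recall Viehweg's fiber product argument. Let $\pi\colon P\to T$ be a projective bundle over a projective manifold, $L$ a line bundle on $P$, $\Delta'$ an effective $\Q$-divisor on $P$, and $G'$ a $\Q$-divisor on $T$. Suppose that $L+G'-\Delta'$ is ample. Let $\cG$ be the saturation of $\pi_*((K_{P/T}+L)\otimes\cJ(\Delta'))$ in $\pi_*(K_{P/T}+L)$. Then there is a line bundle $A$ on $T$ such that
\begin{equation}\label{viehweg}
(\cG^{\otimes k})^{\vee\vee}(kG'+A)\quad\text{is generically generated whenever $kG'$ is integral.}
\end{equation}
To see this, apply Nadel vanishing on the $k$-fold fiber product and Castelnuovo--Mumford regularity on $T$. On a general fiber, the multiplier ideal is the product of the multiplier ideals of the factors.

Write $\xi+G\sim_\Q\Delta+H$ with $\Delta$ effective and $H$ ample. Take $\Delta'=(n+1)\Delta$ and $G'=(n+1)G$. First let $L=(2n+1)\xi$, so that $\cG\subseteq\Sym^{n+1}\Omega$. Nadel vanishing and regularity on a general fiber show that $\cG\ne0$. Over a general complete intersection curve, $\xi$ is nef, and hence $L+G'-\Delta'\equiv n\xi+(n+1)H$ is ample. Applying \eqref{viehweg} over this curve gives
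\[
\deg\cG\ge-(n+1)\rk\cG\cdot\deg G>-\delta
\]
for a suitable $C_2$. By Lemma~\ref{sections}, $\cG$ has full rank. So $\cJ(\Delta')$ is trivial on a general fiber.

Now apply \eqref{viehweg} over $X$ with $L=(n+1)\xi$. Then $\cG=\Omega$, which proves the first assertion. The second follows because $T_X\cong\bigwedge^{n-1}\Omega$.
\end{proof}

\begin{corollary}\label{widths}
\begin{enumerate}
\item Every line bundle $L$ satisfies $w(L)\lesssim\|L\|_D$.
\item If $\delta\ge\epsilon$ and $c_2(X)\cdot D^{n-2}$ is small enough in terms of $n$ and $\epsilon$, then $w(\Omega)^2\lesssim c_2(X)\cdot D^{n-2}$.
\item There are integers $\theta$ and $\delta_0$, depending only on $n$, such that $\delta\ge\delta_0$ implies that $\theta D$ dominates $\Omega$.
\end{enumerate}
\end{corollary}

\begin{proof}
After a small perturbation, the class $G$ in Proposition~\ref{psef} is rational and $\zeta+G$ is big. This gives (1), and with Lemma~\ref{generation} it gives (2).

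For (3), filter $H^0(X\times X,mD\boxtimes mD)$ by the order along the diagonal, with $m$ large and divisible. This space has dimension $\gtrsim m^{2n}$. Its $k$-th graded piece embeds into $H^0(\Sym^k\Omega(2mD))$, so it has dimension $\lesssim(k+1)^{n-1}m^n$ by Lemma~\ref{sections}. Hence a piece with $k\gtrsim m$ is non-zero. It follows that $\xi+CD$ is big for some $C=C(n)$, and Lemma~\ref{generation} applies.
\end{proof}

\subsection{Multiplicities at a very general point}
Let $Z$ be a projective manifold of dimension $N$, and $M$ a big $\Q$-divisor. Let $\tau(M)$ be the supremum of the multiplicities, at a very general point, of the effective $\Q$-divisors that are $\Q$-linearly equivalent to $M$. For $mM$ integral, the kernels of the jet maps filter the trivial bundle $H^0(mM)\otimes\Os_Z$. The graded pieces are subsheaves
\begin{equation}\label{jets}
\cQ_m^j\subseteq\Sym^j\Omega_Z(mM),\qquad\sum_j\rk\cQ_m^j=h^0(mM),\qquad\bigotimes_j\det\cQ_m^j\cong\Os_Z.
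\end{equation}
At a very general point $z$, the fiber of $\cQ^j_m$ consists of the leading forms of the sections of order $j$ at $z$.

\begin{proposition}\label{round}
Let $\deg$ be the degree with respect to a movable curve class on $Z$, and suppose that $\Omega_Z$ is semistable of degree zero. There is $C=C(N)$ such that either $\tau(M)\le C\vol(M)^{1/N}$, or there is a saturated subsheaf $0\ne\cF\subsetneq T_Z$ with the following properties.
\begin{enumerate}
\item $\deg\cF\ge-C\deg M/\tau(M)$.
\item Through a very general point passes a subvariety $F$ with $T_yF=\cF_y$ for general $y\in F$. Some effective $\Q$-divisor in the class $M$ has multiplicity at least $\tau(M)/2$ along $F$.
\item $\cF$ is invariant under the automorphisms of $Z$ that preserve the class $M$.
\end{enumerate}
\end{proposition}

\begin{proof}
In this proof, classes are taken up to $\Q$-linear equivalence, and constants depend only on $N$. Let $z$ be very general. Let $B_s(z)$ be the common zero locus of the sections of $mM$ of order at least $sm$ at $z$, for all $m$. Put $\varepsilon_i=\inf\{s:\dim_zB_s(z)\ge i\}$. Then $0<\varepsilon_1\le\dots\le\varepsilon_N=\tau(M)$. We use two known facts. The first is the inequality of Ambro and Ito \cite{AI20}:
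\begin{equation}\label{AI}
\varepsilon_1\cdots\varepsilon_N\le\vol(M).
\end{equation}
The second is the differentiation lemma (\cite[Proposition 2.3]{EKL95}, see also \cite{AI20}). It says that a section of $mM$ of order $j$ at $z$ has order at least $j-sm$ along each component of $B_s(z)$ through $z$.

\textbf{Step 1.} We attach a subsheaf to each \emph{gap}, that is, to each $k$ with $\varepsilon_{k+1}>4\varepsilon_k$. The argument follows \cite{HK03}. Choose a rational $a\in(\varepsilon_k,2\varepsilon_k)$ and a $k$-dimensional component $F$ of $B_a(z)$ through $z$. It is also a component of $B_{2a}(z)$. A very general point $y\in F$ is very general in $Z$, and $B_a(y)\subseteq B_{2a}(z)$ by the differentiation lemma. So $B_a(y)$ coincides with $F$ near $y$.

The loci $B_a(y)$, for very general $y\in Z$, are fibers of one algebraic family. Hence they are smooth at $y$, and their tangent spaces define a saturated subsheaf $\cF_k\subset T_Z$ of rank $k$ to which $F$ is tangent. These subsheaves are nested and satisfy (3).

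We regard leading forms as polynomials on $T_zZ$. The \emph{degree along a subspace} is the degree on a general translate of that subspace. By the differentiation lemma, leading forms of sections of $mM$ have degree at most $2\varepsilon_km$ along $(\cF_k)_z$.

\textbf{Step 2.} We show that leading forms have large degree in every direction outside $\cF_k$. For $0\ne v\in T_zZ$, let $d(v)$ be the supremum of $\frac1m(\text{degree along }\Co v)$ over all $m$ and all leading forms of sections of $mM$. Counting monomials gives $\vol(M)\le N!\prod d(v_i)$ for every basis $v_1,\dots,v_N$.

By Step 1 there is a basis adapted to the flag of the $\cF_k$ with $d(v_i)\lesssim\varepsilon_i$ for all $i$. If $k$ is a gap and $v\notin(\cF_k)_z$, we may replace some $v_i$ with $i>k$ by $v$. Then \eqref{AI} gives
\begin{equation}\label{long}
d(v)\gtrsim\varepsilon_{k+1}.
\end{equation}

\textbf{Step 3.} Let $\Lambda>4$ be a large constant. If $\varepsilon_{k+1}\le\Lambda\varepsilon_k$ for all $k$, then $\tau(M)\lesssim\vol(M)^{1/N}$ by \eqref{AI}. Otherwise take the largest $k$ with $\varepsilon_{k+1}>\Lambda\varepsilon_k$, and put $\cF=\cF_k$. Then $\varepsilon_{k+1}\ge\Lambda^{-N}\tau(M)$, and (2) follows from the differentiation lemma. It remains to prove (1).

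Let $\cN\subset\Omega_Z$ be the annihilator of $\cF$. Let $\cN/\cN'$ be its last Harder--Narasimhan quotient, of slope $-\mu\le0$. Then $\deg\cF=\deg\cN\ge-N\mu$. Semistability of $\Omega_Z$ gives $\mu_{\max}(\cN')\le0$ and $\mu_{\max}(\Omega_Z/\cN)\le N\mu$. Away from codimension two, $\Sym^j\Omega_Z$ has an increasing filtration with graded pieces
\[
\Sym^{j-b}\cN'\otimes\Sym^{b-l}(\cN/\cN')\otimes\Sym^l(\Omega_Z/\cN),
\]
ordered lexicographically by $(b,l)$. It induces a filtration on $\cQ_m^j$. A non-zero piece of type $(b,l)$ has $l\le2\varepsilon_km$ by Step 1. So its slope is at most
\[
m\deg M-b\mu+2(N+1)\varepsilon_km\mu.
\]

The index $b$ is the degree along the annihilator of $\cN'$, which strictly contains $\cF$. By \eqref{long}, some leading form $f$ of a section of some $m_1M$ has degree $\gtrsim\varepsilon_{k+1}m_1$ along it. Put $m=2em_1$. Multiply $f^e$ by the span of the leading forms of sections of $em_1M$. The result is a space of dimension $h^0(mM/2)$ all of whose non-zero elements have $b\gtrsim\varepsilon_{k+1}m$. For large $e$, the average of $b$ over all pieces, weighted by rank, is therefore at least $c\,\varepsilon_{k+1}m$, where $c>0$ does not depend on $\Lambda$.

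By \eqref{jets} the degrees of all the pieces add up to zero. Thus
\[
\big(c\,\varepsilon_{k+1}-2(N+1)\varepsilon_k\big)\mu\le\deg M.
\]
For $\Lambda$ large this gives (1).
\end{proof}

\section{Main results}\label{main}

\subsection{Lower bounds}
Let $V$ be either $\Omega$ or a non-trivial line bundle, and put $r=\rk V$. Subscripts $1,2$ denote pullbacks to $X\times X$. Set
\[
Y=\Pp(V)\to X,\qquad Z=\Pp(V_1\oplus V_2)\to X\times X.
\]
Scaling $V_1$ defines an action of $\Gm$ on $Z$. The complement $Z^\circ$ of $\Pp(V_1)\cup\Pp(V_2)$ is a principal $\Gm$-bundle over $Y\times Y$. The weight spaces of $H^0(Z,j\xi+x_1+x'_2)$ are
\begin{equation}\label{weights}
H^0(Y,a\xi+x)\otimes H^0(Y,b\xi+x'),\qquad a+b=j,\quad a,b\ge0.
\end{equation}
We extend $\deg$ linearly to $Y$ and $Z$ by $\deg\xi=\mu(V)$ and $\deg x_1=\deg x_2=\deg x$.

\begin{lemma}\label{subsheaves}
On $Y$ and on $Z$, the function $\deg$ is given by a movable curve class, and the cotangent bundle is semistable of degree zero. Let $\cF$ be a non-zero saturated subsheaf of the tangent bundle with $\deg\cF>-\delta$.
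\begin{enumerate}
\item If $V=\Omega$ and $\cF\subseteq T_Y$, then $\cF$ contains $T_{Y/X}$.
\item If $\cF\subseteq T_Z$ is $\Gm$-invariant, then $\cF$ contains the vector field of the action.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove the first assertion for $Z$; the case of $Y$ is the same. The bundle $\Omega_Z$ has degree zero. It is an extension of a subbundle of $(V_1\oplus V_2)(-\xi)$ by $\Omega_1\oplus\Omega_2$. So a non-zero section of $\Omega_Z^{\otimes k}\otimes M$ gives a non-zero section of
\begin{equation}\label{graded}
W\otimes M(-l\xi),
\end{equation}
where $W$ is a tensor product of $l$ bundles $V_i$ and $k-l$ bundles $\Omega_i$. The new section vanishes at least to the same order at each point. Push it forward to $X\times X$ and apply Lemma~\ref{sections} on each factor. We get $\deg M\ge0$, which proves the first assertion. If $V=\Omega$ and $\deg M<\delta$, we also get that $M$ is a multiple of $\xi$.

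Suppose that $V=\Omega$. By the last remark, the annihilator of $\cF$ is defined by a twisted differential form with values in some $\Os(j\xi)$. Such a form is a global section of a direct image on $X$ or $X\times X$. This direct image is associated with a module over $J$ or $J\times J$, because a change of charts acts on tangent vectors along a fiber through its $2$-jet. By Lemma~\ref{bochner}, the fiber of $\cF$ at a general point is invariant under the stabilizer of that point.

A point of $Y$ is a line $\Co z\subset T_xX$. An element $w\in R$ fixes it. It takes a tangent vector with horizontal part $v$ and vertical part $u$ to $(v,u+w(v,z))$. For $v\ne0$, the map $R\to T_xX$, $w\mapsto w(v,z)$, is onto. Indeed, the non-zero tensors in $\Sym^2T_xX\otimes\Omega_x$ that annihilate $R$ have rank $n$, so none has the form $vz\otimes\eta$. Thus $\cF$ contains a non-zero vertical vector. The stabilizer of $\Co z$ in $\SL_n$ acts irreducibly on the vertical space, and (1) follows.

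At a point $[z:z']$ of $Z^\circ$, the vector field of the action is the class of $(z,0)$ modulo $(z,z')$. If $\cF$ contains a non-vertical vector, the same argument shows that it contains $(z,0)$ or $(0,z')$. Otherwise it contains a non-zero vertical vector $(u,u')$. If $u\notin\Co z$, apply a nilpotent element of $\mathfrak{sl}_n$ that kills $z$ and takes $u$ to $z$. The case $u'\notin\Co z'$ is symmetric. In the remaining case $(u,u')$ is itself a multiple of the vector field. This proves (2) for $V=\Omega$.

Suppose that $V$ is a line bundle and that (2) fails. Then $\cF|_{Z^\circ}$ descends to a saturated subsheaf $\cF_0$ of the Atiyah bundle of $V_1\otimes V_2^{-1}$, and $\cF_0$ injects into $T_{X\times X}$. The two components of $Z\smallsetminus Z^\circ$ have degree zero, so $\deg\cF_0=\deg\cF>-\delta$. By Lemma~\ref{sections}, $\det\cF_0$ is trivial. By polystability, $\cF_0$ contains the tangent bundle of one factor. This gives a holomorphic connection on $V$, contrary to $c_1(V)\ne0$.
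\end{proof}

\begin{theorem}\label{gap}
If $\delta\ge\epsilon$, then $w(\Omega)\gtrsim1$. If $\delta\ge\delta_0$, then $w(L)\gtrsim1$ for every non-trivial line bundle $L$.
\end{theorem}

\begin{proof}
Let $V$ be $\Omega$ or $L$. Suppose that $G$ dominates $V$ and $\deg G\le1/q$ for a positive integer $q$. We show that $q\lesssim1$. Put
\[
P=qG+2D,\qquad M=q\xi+P_1+P_2,
\]
so that $\deg P\lesssim1$ and $\deg M\lesssim1$. The proof compares the three exponents
\[
e_1=\frac{r-1}{n+r-1}\;<\;e_2=\frac{2r-1}{2n+2r-1}\;<\;e_3=\frac r{n+r}.
\]
Below, $m$ is large and divisible in terms of all other data. For $0\le a\le qm$, the bundle $\Sym^aV(qmG+mD)$ is generically generated. So $\Sym^aV(mP)$ contains a sum of copies of $\Os(mD)$ of full rank. Together with Lemma~\ref{sections}, this gives
\begin{equation}\label{count}
h:=h^0(Z,mM)\asymp q^{2r-1}m^{2n+2r-1}.
\end{equation}

\textbf{Step 1.} \emph{An effective $\Q$-divisor on $X$ in a class $x$ has multiplicity $\lesssim\deg x$ at a very general point.}

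We may assume that $x$ is big and $\deg x=1$. Then $\vol(x)\le1$. In the second alternative of Proposition~\ref{round} we have $\deg\cF\le-\delta$ by Lemma~\ref{sections}. So $\tau(x)\lesssim1$ in both alternatives.

\textbf{Step 2.} \emph{An effective $\Q$-divisor on $Y$ in a class $j\xi+x$ with $0\le j\le q$ and $\deg x\lesssim1$ has multiplicity $\lesssim q^{e_1}$ at a very general point.}

For $r=1$ this is Step 1, so let $V=\Omega$. After adding a small ample class, the class is big. Its volume is $\lesssim q^{r-1}$ by Lemma~\ref{sections}. Suppose that $\tau=\tau(j\xi+x)$ exceeds a large multiple of $q^{e_1}$. Then Proposition~\ref{round} gives $\cF$ with $\deg\cF>-\delta$. By Lemma~\ref{subsheaves}, the subvariety $F$ is a union of fibers of $Y\to X$. So a non-zero section of $\Sym^{jm}\Omega(mx)$ has order at least $\tau m/2$ at a very general point of $X$. Contraction and Step 1 give $\tau\lesssim\deg(x+jG)\lesssim1$, a contradiction.

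\textbf{Step 3.} \emph{We have $\tau(M)\lesssim q^{e_2}$.}

Otherwise, by \eqref{count}, Proposition~\ref{round} and Lemma~\ref{subsheaves}, a non-zero section of $mM$ has order at least $\tau(M)m/2$ along a $\Gm$-invariant subvariety through a very general point. The same holds for one of its weight components \eqref{weights}. This component comes from $Y\times Y$. Its order at a very general point of $Y\times Y$ is at most the sum of the maximal orders on the two factors. By Step 2 this is $\lesssim q^{e_1}m$, a contradiction.

\textbf{Step 4.} \emph{Many sections have larger order over the diagonal.}

Over the diagonal of $X\times X$, the bundle $Z$ is $\Pp(V\oplus V)$. It contains a diagonal copy $\Sigma$ of $Y$. The $\Gm$-translates of $\Sigma$ fill the preimage in $Z^\circ$ of the diagonal of $Y\times Y$. The conormal bundle of $\Sigma$ in $Z$ is an extension of $V(-\xi)$ by $\Omega$, and $M|_\Sigma=q\xi+2P$. Hence vanishing to order $Km$ along $\Sigma$ imposes at most
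\[
\sum_{i+j<Km}h^0\big(Y,\Sym^i\Omega\otimes\Sym^jV\otimes\Os((qm-j)\xi+2mP)\big)\lesssim(Km)^{n+r}(qm)^{r-1}m^n
\]
conditions, by Lemma~\ref{sections}. Take $K$ to be a small constant times $q^{e_3}$. By \eqref{count}, $H^0(Z,mM)$ has a basis $s_1,\dots,s_h$ at least half of whose members have order at least $Km$ along $\Sigma$.

\textbf{Step 5.} The determinants in \eqref{jets} give a non-zero section, the Wronskian, of
\[
\bigotimes_j{\textstyle\bigwedge^{r_j}}\Sym^j\Omega_Z\otimes\Os(hmM)\subseteq\Omega_Z^{\otimes k}(hmM).
\]
Here $r_j=\rk\cQ^j_m$ and $k=\sum jr_j\le hm\,\tau(M)$. In local coordinates, its components are constant multiples of the determinants $\det(\partial^{I_a}s_b)$ in which exactly $r_j$ of the multi-indices $I_a$ have length $j$. One checks this at a general point, where the matrix is block triangular in a basis adapted to the orders of vanishing.

So the order of the Wronskian along $\Sigma$ is at least $hKm/2-k$. If $q$ is large, this is at least $hKm/4$ by Step 3. The same bound holds along every translate of $\Sigma$.

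Pass to a graded piece \eqref{graded} and apply contraction. We use $G$ for the factors $V_i$. For the factors $\Omega_i$ we use $G$ if $V=\Omega$, and the divisor $\theta D$ of Corollary~\ref{widths} if $V=L$. Next take a weight component. It comes from a section on $Y\times Y$ that vanishes to high order along the diagonal. Restrict it to $Y\times\{y\}$ for a very general $y$, and divide by $hm$.

We obtain an effective $\Q$-divisor on $Y$ of multiplicity at least $K/4$ at $y$. Its class is $j\xi+x$ with $0\le j\le q$. If $V=\Omega$, then $\deg x\lesssim1+\tau(M)/q\lesssim1$, and Step 2 gives $q^{e_3}\lesssim q^{e_1}$. If $V=L$, then $\deg(j\xi+x)\lesssim1+\tau(M)$, and Steps 1 and 3 give $q^{e_3}\lesssim q^{e_2}$. In both cases $q\lesssim1$.
\end{proof}

\subsection{Upper bound}

\begin{theorem}\label{upper}
If $\delta$ is large enough in terms of $n$, then $c_2(X)\cdot D^{n-2}\lesssim1$.
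\end{theorem}

\begin{proof}
Put $c=c_2(X)\cdot D^{n-2}$. By Corollary~\ref{widths}, some $\Sym^k\Omega(k\theta D)$ is generated by global sections outside a proper closed subset $B\subset X$. Let $S$ be a general complete intersection surface of members of $|m_0D|$, and put $V=\Omega|_S$. The bundle $V$ is semistable. Below, intersection numbers are computed on $S$, and $c_2=c_2(V)$. Thus $c_2/D^2\asymp c$.

\textbf{Step 1.} We bound the negativity of $V$ on a curve $\Gamma\subseteq B\cap S$. Such a curve is cut out on $S$ by a prime divisor $E\subset X$, so $D\cdot\Gamma\gtrsim\delta D^2$. Blow up singular points of $\Gamma$, of multiplicities $m_i\ge2$, until its strict transform $\widetilde\Gamma\subset\widetilde S$ is smooth. Let $Q$ be a quotient bundle of $V|_{\widetilde\Gamma}$ of least degree $-e\le0$. Put $b=(D\cdot\Gamma)^2/D^2$.

The curve $\widetilde\Gamma$ is a general complete intersection in the normalization $E^\nu$ of $E$. The map $V|_{\widetilde\Gamma}\to\Omega_{E^\nu}|_{\widetilde\Gamma}$ is generically surjective, so $K_{E^\nu}\cdot\widetilde\Gamma\ge-e$. Adjunction on $S$ and on $E^\nu$ gives $\sum m_i(m_i-1)=\Gamma^2-K_{E^\nu}\cdot\widetilde\Gamma$. Using $m_i^2\le2m_i(m_i-1)$ and the Hodge index theorem, we get
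\begin{equation}\label{selfint}
-\widetilde\Gamma^2=\sum m_i^2-\Gamma^2\le\Gamma^2+2e\le b+2e.
\end{equation}

For an integer $l\ge1$, take a Kawamata cover $g\colon S'\to\widetilde S$ with $g^*\widetilde\Gamma=l\Gamma'$ and with $S',\Gamma'$ smooth. Let $V'$ be the kernel of the map from $g^*V$ onto the pullback of $Q$ to $\Gamma'$. Since $g^*V(-\Gamma')\subseteq V'\subseteq g^*V$, the Harder--Narasimhan slopes of $V'$ with respect to $D$ lie in $[-D\cdot\Gamma',0]$. Apply Bogomolov's inequality and the Hodge index theorem to the factors. This gives
\[
-c_2+\frac el+\frac{\rk Q\cdot\widetilde\Gamma^2}{2l^2}=\frac{\mathrm{ch}_2(V')}{\deg g}\le\frac{nb}{2l^2}.
\]
By \eqref{selfint}, $e\le lc_2+n(b+e)/l$. Taking $l=2n+\lceil\sqrt{b/c_2}\,\rceil$, we find $e\lesssim c_2+\sqrt{bc_2}$. Hence $e/(D\cdot\Gamma)\lesssim c/\delta+\sqrt c$.

The class $\xi+\theta D$ is non-negative on all curves of $\Pp(V)$ that do not map onto such a $\Gamma$. Therefore $M'=\xi+(\theta+\lambda)D$ is nef for some $\lambda\ge0$ with
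\[
\lambda\lesssim c/\delta+\sqrt c.
\]

\textbf{Step 2.} Put $M=\xi+\theta D=M'-\lambda D$. On a resolution of the base ideal of $kM$ we have $M=H+N$, where $H$ is nef and $N$ is effective and does not dominate $S$. Then $D^2\cdot N\equiv0$. So the numbers
\[
a_i=D\cdot N\cdot H^i\cdot M^{n-1-i}=D\cdot N\cdot H^i\cdot M'^{\,n-1-i},\qquad0\le i<n,
\]
are non-negative, and $N\cdot H^i\cdot M^{n-i}\ge-n\lambda a_i$. Moreover,
\[
\sum_ia_i=D\cdot(M^n-H^n)\le D\cdot M^n=n\theta D^2.
\]
Consequently,
\[
\binom{n+1}2\theta^2D^2-c_2=M^{n+1}=H^{n+1}+\sum_{i=0}^nN\cdot H^i\cdot M^{n-i}\ge-n^2\lambda\theta D^2.
\]
Thus $c\lesssim1+c/\delta+\sqrt c$. For large $\delta$ this implies $c\lesssim1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{D}]
The function $\delta(D)$ is continuous on the ample cone. So it suffices to treat rational $D$ with $1\le D^n\le2$. Statements (1) and (3) follow from Corollary~\ref{widths} and Theorem~\ref{gap}. Statement (2) is Theorem~\ref{upper}.
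\end{proof}

\section{Applications}

In this section $D$ varies, and constants may depend on $X$ and on fixed classes.

\subsection{Nef classes of volume zero}

\begin{lemma}\label{global}
Assume \eqref{star}. Then, for all ample real classes $D$,
\begin{equation}\label{twosided}
c_2(X)\cdot D^{n-2}\asymp(D^n)^{(n-2)/n}.
\end{equation}
Moreover, if $D^n=1$, then every class $G\ge0$ satisfies $G\le n(G\cdot D^{n-1})D$.
\end{lemma}

\begin{proof}
Let $D^n=1$. A big line bundle $B$ satisfies $B\cdot D^{n-1}\ge\vol(B)^{1/n}$. So $\delta(D)$ is bounded below by Proposition~\ref{compact}, and Theorem~\ref{D}(1) gives the lower bound. The upper bound follows from Theorem~\ref{D}(2) if $\delta(D)\ge C(n)$, and from Proposition~\ref{compact} otherwise.

It suffices to prove the last assertion for a prime divisor $G$. Since $G$ is big, some multiple of $G$ moves without fixed components. Resolve its base locus, apply Siu's criterion to the moving part, and push forward.
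\end{proof}

Fix a nef class $\alpha\ne0$ with $\alpha^n=0$ and an ample class $A$. For $t\to0^+$ put
\[
D_t=\alpha+tA,\qquad\widehat D_t=D_t/(D_t^n)^{1/n}.
\]
Then $D_t^n\asymp t^d$ for an integer $0<d<n$. If \eqref{twosided} holds for the classes $D_t$, then the polynomial $c_2(X)\cdot D_t^{n-2}$ vanishes to order $d-2d/n$. This must be an integer, so
\begin{equation}\label{half}
n=2d.
\end{equation}
In that case $\alpha^d\cdot A^d>0$, and $\alpha^{d+1}$ is zero against all products of divisors. Let $U\subseteq N^1(X)$ be the smallest rational subspace containing $\alpha$.

\begin{lemma}\label{power}
Assume \eqref{star}. There is a linear form $\ell$ on $U$ such that
\[
\alpha^d\cdot(A+\beta)^d=(1+\ell(\beta))^d\,\alpha^d\cdot A^d\qquad\text{for all }\beta\in U.
\]
\end{lemma}

\begin{proof}
Fix $\beta\in U$. Put $b_s=A+s\beta$ and $\varphi(s)=\alpha^d\cdot b_s^d$. Let $I$ be the set of $s\in\R$ such that $\alpha+ub_s$ is ample for small $u>0$. It is an open interval containing $0$. Since $u^d\varphi(s)=\alpha^d\cdot(\alpha+ub_s)^d$, the function $\varphi^{1/d}$ is positive and concave on $I$. If $I=\R$, then $\varphi$ is constant.

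Let $s_1$ be a finite endpoint of $I$. We claim that $\varphi(s_1)=0$. Suppose not. Let $s\in I$ be close to $s_1$, and let $u$ be small in terms of $s$. Then $(\alpha+ub_s)^n\gtrsim u^d$ and $A\cdot(\alpha+ub_s)^{n-1}\lesssim u^{d-1}$, with constants independent of $s$. By Siu's criterion, $\alpha+u(b_s-3\eta A)$ is big for some $\eta>0$ independent of $s$. Taking $s$ close enough to $s_1$, we find $u_0>0$ such that $B=\alpha+u_0(b_{s_1}-2\eta A)$ is big.

Apply the cone theorem to a small effective multiple of $B$. It shows that the closed cone of curves is generated by its part where $B+u_0\eta A\ge0$ and by finitely many rational rays. For $0<u\le u_0$, the class $\alpha+ub_{s_1}$ is positive on the non-zero elements of the first part. On a ray where $\alpha>0$, it is positive for small $u$. On a ray where $\alpha=0$, all of $U$ vanishes because the ray is rational, so the class is positive there too. By Kleiman's criterion $s_1\in I$. This contradiction proves the claim.

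Let $\psi(s)$ be the coefficient of $u^{d-1}$ in $c_2(X)\cdot(\alpha+ub_s)^{n-2}$. Letting $u\to0$ in \eqref{twosided} gives $\psi\asymp\varphi^{(d-1)/d}$ on $I$. Since $\psi$ is a polynomial, the order of $\varphi$ at $s_1$ is divisible by $d$. Hence $\varphi$ is a multiple of $(s-s_1)^d$.

In both cases $\varphi(s)=\varphi(0)(1+s\ell(\beta))^d$, where $\ell(\beta)=\alpha^d\cdot A^{d-1}\cdot\beta/(\alpha^d\cdot A^d)$.
\end{proof}

\begin{proposition}\label{contract}
Assume \eqref{star}. Then there are automorphisms $g_i$ of $X$ with $g_i^*\alpha\to0$.
\end{proposition}

\begin{proof}
Suppose that $\delta(D_{t_i})$ is bounded for some sequence $t_i\to0$. By \eqref{star} and Proposition~\ref{compact}, there are automorphisms $g_i$ such that $g_i^*\widehat D_{t_i}$ is bounded. Then $g_i^*D_{t_i}\to0$. Since $0\le\alpha\le D_{t_i}$, we are done. So assume that $\delta(D_t)\to\infty$. We derive a contradiction.

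Write $\|\cdot\|_t$ for the norm attached to $\widehat D_t$. By \eqref{half}, $\|x\|_t\asymp t^{1/2}\|x\|_{D_t}$. For a fixed class $x$ we have $x\cdot D_t^{n-1}=O(t^{d-1})$ and $x^2\cdot D_t^{n-2}=O(t^{d-2})$. If $\alpha^d\cdot(A+sx)^d$ does not depend on $s$, then both exponents increase by one. For $x=\alpha$, both numbers are $O(t^d)$. Hence
\[
\|x\|_t\lesssim t^{-1/2}\ \text{ for }x\in U,\qquad\|x\|_t\lesssim1\ \text{ for }x\in\ker\ell,\qquad\|\alpha\|_t\lesssim t^{1/2}.
\]
Note that $\alpha\in\ker\ell$. So the lattice $U\cap\Pic(X)$ has bounded covolume for $\|\cdot\|_t$, and its covolume tends to zero if $\ell=0$. By Theorem~\ref{D}(3), its non-zero vectors have norm bounded below. Minkowski's theorems now show that $\ell\ne0$, and that the covering radius of the lattice is bounded as $t\to0$.

Choose $\beta\in U$ with $\ell(\beta)=1$. By Lemma~\ref{power}, $\alpha^d\cdot(A+s(A-\beta))^d$ does not depend on $s$, so $\|A-\beta\|_t\lesssim1$. Since $D_t=(\alpha+t\beta)+t(A-\beta)$, the distance from $\widehat D_t$ to $U$ tends to zero. Thus, for each fixed $k$ and all small $t$, there is a line bundle $L=k\widehat D_t+x$ with $\|x\|_t\le C$, where $C$ does not depend on $k$.

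By Proposition~\ref{psef}(1) and Lemma~\ref{global}, $x\ge-C'\widehat D_t$ with $C'$ independent of $k$. Fix $k>C'$. Then $L$ is big, and $L\cdot\widehat D_t^{n-1}$ is bounded. This contradicts $\delta(D_t)\to\infty$.
\end{proof}

\subsection{The cone conjecture}

\begin{proof}[Proof of Theorem~\ref{A}]
By \eqref{star} and local polyhedrality, both $\Nef^+(X)$ and the effective nef cone consist of zero and the big nef classes. Let $\Gamma$ be the image of $\Aut(X)$ in $\mathrm{GL}(\Pic X)$. Choose a rational linear form $\eta$ that is positive on the non-zero pseudoeffective classes and has trivial stabilizer in $\Gamma$. Put
\[
\Pi=\{x\in\Nef(X):\eta(x)\le\eta(gx)\text{ for all }g\in\Gamma\}.
\]
Let $A$ be an ample line bundle. Its stabilizer in $\Gamma$ is finite, so only finitely many $g$ have $\eta(gA)$ below a given bound. Near a big class we have $x\ge cA$ with $c>0$, and hence $\eta(gx)\ge c\,\eta(gA)$. It follows that every big nef class has a translate in $\Pi$, and that $\Pi$ is locally rational polyhedral at its big points.

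By Proposition~\ref{contract}, every non-zero point of $\Pi$ is big. As $\Pi\cap\{\eta=1\}$ is compact, $\Pi$ is rational polyhedral. Its translates have disjoint interiors by the choice of $\eta$. So $\Pi$ is the required fundamental domain.

If $n$ is odd, then every non-zero nef class is big by Lemma~\ref{global} and \eqref{half}. Hence $\Nef(X)$ itself is rational polyhedral.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
An irrational boundary ray $\R_{\ge0}\alpha$ of $\Nef(X)$ is not big, by local polyhedrality. Assume first that \eqref{star} holds. Then Theorem~\ref{A} applies. If $\alpha$ exists, then $n$ is even by \eqref{half}, and $\Gamma$ is infinite by Proposition~\ref{contract}. In that case the two boundary rays are the eigenrays of a hyperbolic element of $\SL_2(\mathbb Z)$, so both are irrational.

Now assume that a boundary ray of the pseudoeffective cone is spanned by a line bundle $E$. Then $\Gamma$ is finite, and it suffices to show that $\alpha$ does not exist. If it does, it spans the other boundary ray. Writing $A$ as a combination of $\alpha$ and $E$, we get $E\cdot D_t^{n-1}\asymp t^{d-1}$. So $E\cdot\widehat D_t^{n-1}\to\infty$. The least degree of a big line bundle also tends to infinity, by Proposition~\ref{compact} and the finiteness of $\Gamma$. Thus $\delta(D_t)\to\infty$, and Theorem~\ref{D} gives \eqref{half}.

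The rational binary form $x^n$ therefore has an irrational root of multiplicity $n/2$. So it is a multiple of $Q^{n/2}$ for an irreducible indefinite rational quadratic form $Q$. By Pell's equation, $Q$ has an integral isometry $g$ with positive eigenvalues that expands $\alpha$. For a suitable line bundle $L$, the rays of $g^kL$ tend to the ray of $\alpha$ from the ample side. We obtain infinitely many ample line bundles of the same volume. Since $\Gamma$ is finite, this contradicts \cite[Theorem 5.6]{Ser26}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{C}]
Suppose that $\rho(X)\ge2$ and that the boundary of $\Nef(X)$ has no non-zero rational point. By local polyhedrality, no boundary class is big. So the nef cone is the pseudoeffective cone, and \eqref{star} holds. By Lemma~\ref{global} and \eqref{half}, $n$ is even, and the form $x^n$ has multiplicity $n/2$ at every non-zero boundary point.

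The boundary is a topological hypersurface, and it does not lie in a hyperplane. Each component of its Zariski closure occurs in $x^n$ with multiplicity $n/2$. Hence $x^n$ is a multiple of $Q^{n/2}$ for a quadratic form $Q$, which we may take rational and positive on ample classes. The ample cone is a component of $\{Q>0\}$, so $Q$ has signature $(1,\rho(X)-1)$. By our assumption $Q$ has no non-trivial rational zero. Meyer's theorem gives $\rho(X)\le4$.
\end{proof}

\end{document}
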